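\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bi}{\mathbf i}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\title[Random multilinear operator inequalities]
{On Random Multilinear Operator Inequalities Beyond the Exponent One Half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

An average over a sparse random set of integers ought to be close to the average over a full interval, simultaneously for all functions being averaged. For linear averages the Fourier transform confirms this. Christ \cite{christ} studied averages with $M$ additional bounded factors, over random subsets of $[-N,N]$ of density $N^{-\gamma}$. He proved that the difference of the two averaging operators has expected norm $O(N^{-\eps})$ when $\gamma<2^{-M}$, and left open whether larger $\gamma$ are allowed.

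Later work has mostly concerned arithmetic progressions, and is phrased in terms of Gaussian widths or of Szemer\'edi's theorem with random differences. The following ranges have been reached.
\begin{enumerate}
\item Frantzikinakis, Lesigne and Wierdl, who had studied these averages independently \cite{flw1}, obtained $\gamma<1/(M+2)$ in \cite{flw2}.
\item Methods from the theory of locally decodable codes give $\gamma<2/(M+2)$. See \cite{bdg}, \cite{bg} for even $M$, and \cite{agkm}, \cite{bc} for odd $M$.
\item For Szemer\'edi's theorem, Dahia \cite{dahia} obtained $\gamma<c/\log\log(M+2)$, using small arithmetic Kakeya sets \cite{gr}. As he observes, that method cannot pass $\gamma=\frac12$.
\end{enumerate}
Each of these ranges shrinks to a point as $M\to\infty$, and none extends past $\frac12$ when $M\ge2$.

We strengthen Christ's inequality in two ways. The power saving holds for all $\gamma<1/(2-2^{-M})$, hence beyond $\frac12$ for every $M$. For progressions with $\gamma<\frac12$, it holds even when $M$ grows like a power of $N$. The full range $\gamma<1$ is not reached.

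The example of \S\ref{section:example} limits the rate at which $M$ can grow. The results are stated in \S\ref{section:results}. Both main proofs bound the entropy of the functions which need to be considered, by reconstructing them from their values on a small set.

\section{An Obstruction}\label{section:example}

Let $s(\omega,d)$ be independent $\{0,1\}$-valued random variables of mean $p$. Put
\[
r(\omega,d)=(Np)^{-1}\big(s(\omega,d)-p\big)\quad\text{for } |d|\le N,
\]
and $r(\omega,d)=0$ for other $d\in\Z$. Let $L_0,\dots,L_M:\Z^2\to\Z$ be linear forms such that no two of $x,y,L_0,\dots,L_M$ are proportional. The operators of \cite{christ} are
\[
T_\omega(f,g_1,\dots,g_M)(x)=\sum_y f(y)\,r(\omega,L_0(x,y))\prod_{j=1}^Mg_j(L_j(x,y)).
\]
The norm $\norm{T_\omega}_\op$ is that of a multilinear map $\ell^2\times(\ell^\infty)^M\to\ell^2$. We usually omit $\omega$ from $r$ and $s$.

\begin{observation}\label{obs}
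Let $L_0=y-x$ and $L_j=x+(j+1)(y-x)$. If $M\ge4Np$ then $\E\norm{T_\omega}_\op\ge1-p$.
\end{observation}

Let $D=\{d\in[-N,N]:s(d)=1\}$ and $P(d)=\prod_{a\in D}(d-a)$. Suppose that $|D|\le M+1$. The powers $(x+jd)^n$, $0\le j\le n$, span the binary forms of degree $n$, so $P(d)=\sum_{j=0}^{M+1}P_j(x+jd)$ for some real polynomials $P_j$. Test $T_\omega$ on the functions $e^{itP_j}$, with the first two truncated to a very long interval. This gives $\norm{T_\omega}_\op\ge|\sum_dr(d)e^{itP(d)}|$. Averaging over $t\in[0,2\pi]$ gives $\norm{T_\omega}_\op\ge(1-p)|D|/(Np)$. Finally, by Markov's inequality,
\[
\E\big(|D|\one_{|D|\le M+1}\big)=(2N+1)p\,\Pr\big(\mathrm{Bin}(2N,p)\le M\big)\ge Np.
\]

\section{Results}\label{section:results}

\begin{theorem}\label{thm:main}
Let $M\ge1$, fix $L_0,\dots,L_M$, and let
\[
0\le\gamma<\gamma_M:=\frac1{2-2^{-M}}.
\]
There are $\eps>0$ and $C<\infty$ such that $\E\norm{T_\omega}_\op\le CN^{-\eps}$ whenever $N\ge1$ and $p\ge N^{-\gamma}$.
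\end{theorem}

The first values of $\gamma_M$ are $\frac23,\frac47,\frac8{15}$, against $\frac23,\frac12,\frac25$ for $2/(M+2)$. Thus the exponent agrees with the known one for $M=1$, and is larger for every $M\ge2$. One expects the bound $N^{o(1)}(Np)^{-1/2}$ for all $M$ and all $\gamma<1$. We prove neither that rate nor that range.

The exponent $\eps$ produced by the proof deteriorates rapidly with $M$. Below $\frac12$, a second argument removes this dependence.

\begin{theorem}\label{thm:long}
For each $0\le\gamma<\frac12$ there are $\eps>0$ and $C<\infty$, depending on $\gamma$ alone, with the following property. Let $M\ge1$, and let $a_1,\dots,a_M\in\Z\setminus\{0,1\}$ be distinct, with $|a_j|\le B$. Put $L_0=y-x$ and $L_j=x+a_j(y-x)$. Then
\[
\E\norm{T_\omega}_\op\le CB^CN^{-\eps}\qquad\text{for all } N\ge1\text{ and } p\ge N^{-\gamma}.
\]
\end{theorem}

In particular there is a power saving for progressions of length $N^c$, where $c=c(\gamma)>0$. By Observation~\ref{obs} this is best possible, apart from the value of $c$.

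Theorem~\ref{thm:main} has consequences parallel to those in \cite{christ}. Let
\[
T^*_\omega(f,g_1,\dots,g_M)(x)=\sup_{\xi}|T_\omega(e_\xi f,g_1,\dots,g_M)(x)|,\qquad e_\xi(y)=e^{-i\xi y}.
\]
Christ's range for this operator is $\gamma<2^{-M-1}$. The next range always contains $[0,\frac14]$.

\begin{theorem}\label{thm:maximal}
For $M\ge1$ and $0\le\gamma<\gamma_M/2$, the conclusion of Theorem~\ref{thm:main} holds for $T_\omega^*$.
\end{theorem}

Now select each $n\ge1$ independently with probability $n^{-\gamma}$, and let $n_1<n_2<\cdots$ be the selected integers.

\begin{theorem}\label{thm:ergodic}
Let $\ell\ge2$ and $0\le\gamma<\gamma_{\ell-1}$. Almost surely, for every measure-preserving transformation $\tau$ of a probability space and all $f_1,\dots,f_\ell\in L^\infty$, the averages
\[
N^{-1}\sum_{i=1}^N\prod_{j=1}^\ell f_j\circ\tau^{jn_i}
\]
converge in $L^2$ to the limit of $N^{-1}\sum_{n=1}^N\prod_jf_j\circ\tau^{jn}$. They converge almost everywhere whenever the latter averages do.
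\end{theorem}

The latter averages converge in $L^2$ by \cite{hk}. They converge almost everywhere if $\ell=2$ \cite{bourgain}, and, according to the recent preprint \cite{openai}, if $\tau$ is invertible and mixing.

Throughout, a function is called \emph{bounded} if it takes values in the closed unit disc. The nearest point projection of $\mathbb C$ onto that disc is denoted by $\Pi$; it is $1$-Lipschitz. Norms on finite sets refer to the uniform probability measure. The letter $\sigma$ is reserved for independent uniform signs. We use three standard facts about them.
\begin{itemize}
\item Deleting terms from $\sum\sigma_iv_i$ does not increase its expected seminorm.
\item For independent $s_i$, one has $\E\norm{\sum(s_i-\E s_i)v_i}\le2\E\norm{\sum\sigma_is_iv_i}$.
\item If $\mathcal N$ is a finite set of bounded sequences of length $K$, then
\end{itemize}
\begin{equation}\label{eq:finite}
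\E\max_{v\in\mathcal N}\Big|K^{-1}\sum_{i}\sigma_iv_i\Big|\le C\big(K^{-1}\log(2|\mathcal N|)\big)^{1/2}.
\end{equation}

\section{A Preliminary Reduction}\label{section:prelim}

Put $k=M+2$. The forms $x,y,L_1,\dots,L_M$ can be written, in this order, as $\lambda_j(n_0x+b_jL_0)$ for $1\le j\le k$. Here $n_0\ge1$ is an integer, the $\lambda_j$ are nonzero rationals, and the $b_j$ are distinct integers with $b_1=0$. Take $n_0x$ and $L_0$ as new variables. Compose the $j$-th function with multiplication by $\lambda_j$, giving it the value $0$ at nonintegers. The form dual to $T_\omega$ becomes
\[
\cT(f_1,\dots,f_k)=\sum_{x,d\in\Z}r(d)\prod_{j=1}^kf_j(x+b_jd),
\]
where $f_1,f_2$ lie in the unit ball of $\ell^2$ and the other $f_j$ are bounded. Let $B\ge\max|b_j|$ be an integer. In Theorem~\ref{thm:long} the $b_j$ are $0,1,a_1,\dots,a_M$.

For $\rho$ supported in $[-N,N]$, let
\[
U(\rho)=\sup_{f_j\text{ bounded}}\Big|N^{-1}\sum_{0\le x<N}\sum_d\rho(d)\prod_{j=1}^kf_j(x+b_jd)\Big|.
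\]

\begin{lemma}\label{lemma:ltwo}
$\norm{T_\omega}_\op\le C\big(U(r)+U(r)^{1/3}\big)$, where $C$ depends only on $b_2$.
\end{lemma}

\begin{proof}
Write $U=U(r)$. Taking $f_1,f_2$ to be characters shows that $\norm{\widehat r}_\infty\le U$. Since $|r|\le r+2N^{-1}$, it follows that
\begin{equation}\label{eq:positive}
|\cT(f_1,\dots,f_k)|\le U\norm{f_1}_{\ell^2}\norm{f_2}_{\ell^2}+2N^{-1}\norm{f_1}_{\ell^1}\norm{f_2}_{\ell^1}.
\end{equation}
Partition the range of $x$ into intervals of length $N$. The corresponding ranges of $x+b_2d$ have length $O(N)$ and bounded overlap. By Cauchy--Schwarz it is enough to treat one interval, and then $\norm{f_j}_{\ell^1}\le CN^{1/2}$ for $j=1,2$.

Split $f_1$ and $f_2$ at the height $AN^{-1/2}$. The term with both small parts is at most $A^2U$. The large parts have $\ell^1$ norm at most $N^{1/2}/A$, so by \eqref{eq:positive} the other terms are $O(U+A^{-1})$. Take $A=U^{-1/3}$.
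\end{proof}

We next pass to the group $G=\F_q^m$, where $q>2B$ is prime. Let $d_1,\dots,d_K$ be independent and uniform in $G$. For a tuple $f=(f_1,\dots,f_k)$ of bounded functions on $G$, put
\[
\phi_f(d)=\E_{x\in G}\prod_{j=1}^kf_j(x+b_jd),\qquad
\Lambda(f)=K^{-1}\sum_{i=1}^K\sigma_i\phi_f(d_i),
\]
and let $W(K)=\E\sup_f|\Lambda(f)|\le1$.

\begin{lemma}\label{lemma:transfer}
Let $m\ge1$ and $Np\ge1$. There is a prime $q>2B$ with $q^m\ge N$ such that, whenever $s_d$ $(|d|\le N)$ are independent $\{0,1\}$-valued variables with means at most $p$,
\[
\E\,U(\sigma s)\le(CB)^{2m}Np\,W(K),\qquad K=\lceil pq^m\rceil .
\]
Here $C$ is absolute.
\end{lemma}

\begin{proof}
Since terms may be deleted, we can assume that all the means equal $p$. After translating the $f_j$, we can let $d$ range over $[0,2N]$. Put $R=\lceil(2N+1)^{1/m}\rceil$ and choose $q$ with $(2B+2)R<q\le(4B+4)R$. Then $N\le|G|\le(CB)^mN$.

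Represent $x$ and $d$ by their vectors of $m$ digits in base $R$. Pull each $f_j$ back by the homomorphism $v\mapsto\sum_lv_lR^{l-1}$ from $\Z^m$ to $\Z$. The vectors $x+b_jd$ lie in a box which injects into $G$, so the $f_j$ may be regarded as functions on $G$. As $b_1=0$, the restriction on $x$ can be incorporated into $f_1$.

Let $S(n)$ be the expectation of $\sup_f|\sum_{d\in D}\sigma_d\phi_f(d)|$ for a uniformly random set $D\subset G$ of size $n$. Adjoining independent terms for the remaining $d\in G$ gives
\[
\E\,U(\sigma s)\le N^{-1}|G|\,\E S(n),\qquad n\sim\mathrm{Bin}(|G|,p).
\]
The function $S$ is nondecreasing, and averaging over subsets shows that $S(n)/n$ is nonincreasing. Hence $\E S(n)\le\E(1+n/K)S(K)\le2S(K)$. On the other hand, the number $K'$ of distinct $d_i$ has mean at least $K/2$. Deleting repetitions gives $KW(K)\ge\E S(K')\ge S(K)/2$. Since $K\le2p|G|$, the lemma follows.
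\end{proof}

If $p\ge N^{-\gamma}$ then $|G|^{1-\gamma}\le K\le|G|$. By symmetrization and the two lemmas, Theorems~\ref{thm:main} and \ref{thm:long} follow respectively from the next two statements.

\begin{proposition}\label{prop:main}
Fix $b_1,\dots,b_k$ and $0\le\gamma<\gamma_M$. There are $m$, $C$ and $\eps>0$ such that $W(K)\le Cq^{-\eps}$ whenever $K\ge|G|^{1-\gamma}$.
\end{proposition}

\begin{proposition}\label{prop:long}
For $0\le\gamma<\frac12$ there are $m$ and $C$, depending only on $\gamma$, such that $W(K)\le CB^Cq^{-1/10}$ whenever $|G|^{1-\gamma}\le K\le|G|$.
\end{proposition}

\section{Reduction of rank}\label{section:rank}

A subspace of index $Q$ contains about $K/Q$ of the $d_i$. A reconstruction which uses only the original configurations can therefore be expected to need $|G|/K$ initial values. This is less than $K$ only if $\gamma<\frac12$. To do better we replace $\Lambda$ by a form whose configurations involve more of the $d_i$ than they have independent linear parameters.

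We call elements of $\Z^n$ \emph{words}, and their coordinates \emph{letters}. For a word $w$ and $\bi\in\{1,\dots,K\}^n$, write $w\cdot d_\bi=\sum_lw_ld_{i_l}$.

Fix $\nu\ge1$ and put $n=2^{M+1}\nu$. Divide the $n$ coordinates into $2\nu$ consecutive blocks of size $2^M$. Let $\Sigma_l(v)$ be the sum of the coordinates of $v$ in the $l$-th block, and define
\[
V=\{v\in\F_q^n:(-1)^l\Sigma_l(v)\text{ is independent of }l\},\qquad
\kappa=1-2^{-M}\Big(1-\frac1{2\nu}\Big).
\]
For every set $I$ of coordinates,
\begin{equation}\label{eq:density}
\dim\{v\in V:v\text{ is supported in }I\}\le\kappa|I|.
\end{equation}
Indeed, suppose that $I$ meets $u$ blocks, so that $u\ge2^{-M}|I|$. If $u<2\nu$ then all block sums must vanish, which imposes $u$ independent conditions. If $u=2\nu$ there are $u-1$ independent conditions. In both cases there are at least $(1-\frac1{2\nu})u$.

\begin{lemma}\label{lemma:CS}
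For each $j$ there are a finite set $\cW\subset\Z^n$ with $|\cW|\ge2$ and an exponent $E\ge2$, depending only on $\nu$ and $b_1,\dots,b_k$, with these properties. All differences of words in $\cW$ lie in $V$ modulo $q$. For all $d_i,\sigma_i$ and all bounded $f_1,\dots,f_k$,
\[
|\Lambda(f)|^E\le\Big|\E_x\E_\bi\prod_{w\in\cW}g_w(x+w\cdot d_\bi)\Big|,
\]
where each $g_w$ is $f_j$ or $\overline{f_j}$.
\end{lemma}

The signs do not appear on the right. The first step of the proof is a form of the path trick of Bhangale, Khot and Minzer \cite{bkm}.

\begin{proof}
The normalization $b_1=0$ will not be used, so we may take $j=1$. Define
\[
Ag(x)=\E_i\,\sigma_i\,g(x+(b_2-b_1)d_i)\prod_{j\ge3}f_j(x+(b_j-b_1)d_i).
\]
Then $\Lambda(f)=\langle Af_2,\overline{f_1}\rangle$. By Cauchy--Schwarz and the spectral theorem,
\[
|\Lambda(f)|^{2\nu}\le\langle AA^*\overline{f_1},\overline{f_1}\rangle^\nu\le\langle(AA^*)^\nu\overline{f_1},\overline{f_1}\rangle.
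\]
After expansion and a translation of $x$, the right side has the form
\begin{equation}\label{eq:words}
\E_x\E_\bi\prod_l\sigma_{i_l}\prod_wg_w(x+w\cdot d_\bi),
\end{equation}
with distinct words $w$ of length $2\nu$. Two of them,
\[
w^0=(b_1,b_2,\dots,b_1,b_2),\qquad w^1=(b_2,b_1,\dots,b_2,b_1),
\]
carry $f_1$ and $\overline{f_1}$. The others are indexed by $l\le2\nu$ and $j\ge3$. Such a word agrees with $w^1$ before position $l$, has the letter $b_j$ there, and agrees with $w^0$ afterwards.

All words containing a given letter $b$ can be removed from an expression \eqref{eq:words}, with or without signs, in $n'\ge2$ indices. Replace $x$ by $x-b\sum_ld_{i_l}$. A factor with $w_l=b$ is now independent of $i_l$, and each sign is also independent of some index. Apply Cauchy--Schwarz once in each index, and H\"older's inequality in $x$. The $2^{n'}$-th power of the modulus of \eqref{eq:words} is then at most
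\[
\E_x\E_{\bi^0,\bi^1}\prod_{e\in\{0,1\}^{n'}}\ \prod_{w\text{ not containing }b}
g_{w,e}\Big(x+\sum_l(w_l-b)d_{i_l^{e_l}}\Big),
\]
where $g_{w,e}$ is $g_w$ or its conjugate. Now add $b\sum_l(d_{i^0_l}+d_{i^1_l})$ to $x$. The result has the form \eqref{eq:words} with $2n'$ indices and no signs. Its words arise from the surviving words by replacing each letter $w_l$ by either $(w_l,b)$ or $(b,w_l)$. They are distinct, because $w_l\ne b$.

Do this for $b=b_3,\dots,b_k$ in turn. A letter of a word persists in all its descendants, so exactly the descendants of $w^0$ and $w^1$ remain. Each original position has become a block of size $2^M$. At each stage, all block sums of all surviving words change by the same amount. The vector of block sums of a difference of two final words is therefore $0$ or $\pm(w^0-w^1)$. Such a difference lies in $V$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{section:proof}

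Fix a set $\cW$ from Lemma~\ref{lemma:CS}, and $\zeta\in\Z^n$ such that the integers $\beta_w=w\cdot\zeta$, $w\in\cW$, are distinct. Let $\E'_\bi$ denote the average over tuples with distinct entries. For bounded functions it differs from $\E_\bi$ by at most $n^2/K$. Define the dual functions
\[
\cD_wg(x)=\E'_\bi\prod_{w'\ne w}g_{w'}\big(x+(w'-w)\cdot d_\bi\big).
\]
Let $\cC_w$ be the set of all $\cD_wg$ with the $g_{w'}$ bounded. It contains $0$, and is closed under conjugation and under multiplication by unimodular constants. Put $\norm{f}_w=\sup_{F\in\cC_w}|\E_xfF|$, so that $\norm f_w\le\norm f_1$. Duality and telescoping give
\begin{equation}\label{eq:duality}
\norm{\cD_wg-\cD_wg'}_1\le\sum_{w'\ne w}\norm{g_{w'}-g'_{w'}}_{w'}
\end{equation}
for bounded tuples $g,g'$. We will bound the entropy of $\cC_w$ by means of three lemmas.

\subsection*{Three lemmas}
The first is the weak regularity lemma, in the form given by the argument of \cite{ttv}. For $0<\eta\le1$ let $t=\lceil\eta^{-2}\rceil$. Define $\Psi_\eta(z_1,\dots,z_t)=u_t$, where $u_0=0$ and $u_l=\Pi(u_{l-1}+\eta\overline{z_l})$. Then
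\begin{equation}\label{eq:lipschitz}
|\Psi_\eta(z)-\Psi_\eta(z')|\le\eta\sum_l|z_l-z_l'|,\qquad \eta t\le2/\eta.
\end{equation}

\begin{lemma}\label{lemma:regularity}
For every bounded $f$ there are $F_1,\dots,F_t\in\cC_w$ such that $\norm{f-\Psi_\eta(F_1,\dots,F_t)}_w\le\eta$.
\end{lemma}

\begin{proof}
If $\norm{f-u_{l-1}}_w>\eta$, choose $F_l$ with $\operatorname{Re}\E_x(f-u_{l-1})F_l>\eta$. Then $\norm{f-u_l}_2^2<\norm{f-u_{l-1}}_2^2-\eta^2$. This cannot happen $t$ times. Once it fails, let the remaining $F_l$ be $0$.
\end{proof}

The second lemma leads from a very small set to a whole vector space in a bounded number of steps. Small sets built from digits were introduced into this subject by Dahia \cite{dahia}, following \cite{gr}, and are used there in a single step.

\begin{lemma}\label{lemma:chain}
For each $\delta>0$ there is an integer $J$ with the following property. For all $c\ge1$ and all primes $q$ there are sets $X_{w,\tau}\subset\F_q^c$, for $w\in\cW$ and $0\le\tau\le J$, such that $|X_{w,0}|\le(Jq)^{\delta c}$ and $X_{w,J}=\F_q^c$. Moreover, if $\tau\ge1$ and $y\in X_{w,\tau}$, then there is $z\in\F_q^c$ with
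\[
y+(\beta_{w'}-\beta_w)z\in X_{w',\tau-1}\qquad\text{for all }w'\ne w.
\]
\end{lemma}

\begin{proof}
Let $R=4\max\beta_w^2$ and $I_{w,\tau}=\{y\in\Z:|y|\le R+\beta_w^2+\tau\}$. These intervals have the last property. For $0\le y\in I_{w,\tau}$ take $z=2\beta_w$; then
\[
-R\le y+2\beta_w(\beta_{w'}-\beta_w)=y-\beta_w^2+\beta_{w'}^2-(\beta_{w'}-\beta_w)^2\le R+\beta_{w'}^2+\tau-1.
\]
For $y<0$ take $z=-2\beta_w$. The property is inherited by Cartesian powers and by homomorphic images.

Choose $J\ge2$ with $|I_{w,0}|\le J^\delta$ for all $w$, and let $e=\lceil\log_Jq\rceil$. Map $I_{w,\tau}^e$ to $\F_q$ by $v\mapsto\sum_lv_lJ^{l-1}$, and let $X_{w,\tau}$ be the $c$-th Cartesian power of the image. Since $I_{w,J}\supset[0,J)$, the last set is $\F_q^c$. The first has at most $J^{\delta ec}\le(Jq)^{\delta c}$ elements.
\end{proof}

The third lemma is where the rank matters. Let $\Xi:G\to\F_q^c$ be a uniformly random linear map, and let $Q=q^c$. For $z\in\F_q^c$ put
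\[
\chi_z(\bi)=Q^{\dim V}\,\one\big[\,\Xi(v\cdot d_\bi)=(v\cdot\zeta)z\text{ for all }v\in V\,\big].
\]

\begin{lemma}\label{lemma:sample}
Suppose that $K\ge n$, and that $Q^\kappa/K$ and $q^{2n}Q/|G|$ are at most $\frac12$. There is a quantity $\Gamma=\Gamma(d_1,\dots,d_K)$ such that
\[
\E_\Xi\big|\E'_\bi(\chi_z(\bi)-1)\Phi(\bi)\big|^2\le\Gamma
\]
for every $z$ and every bounded $\Phi$ not depending on $\Xi$, and
\[
\E\,\Gamma\le C_n\big(Q^\kappa/K+q^{2n}Q/|G|\big).
\]
\end{lemma}

\begin{proof}
Let $\p\!:\F_q^K\to G$ be the linear map taking the $i$-th basis vector to $d_i$. For a tuple $\bi$ with distinct entries, let $V_\bi\subset\F_q^K$ be the copy of $V$ in the coordinates $i_1,\dots,i_n$. For two such tuples put
\[
\Delta=2\dim V-\dim\p(V_\bi+V_{\bi'}).
\]
The event $\chi_z(\bi)\ne0$, if nonempty, prescribes $\Xi$ on $\p V_\bi$. If $\Delta=0$, then $\chi_z(\bi)$ and $\chi_z(\bi')$ are therefore independent with mean $1$. In every case their means, and the mean of their product, are at most $Q^\Delta$. Expanding the square, we may take $\Gamma=4\E'_\bi\E'_{\bi'}Q^\Delta\one_{\Delta>0}$.

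Write $\Delta=\Delta_1+\Delta_2$, where $\Delta_1=\dim(V_\bi\cap V_{\bi'})$ and $\Delta_2$ is the dimension of the kernel of $\p$ on $V_\bi+V_{\bi'}$. A union bound over $u$-tuples of independent vectors gives $\Pr(\Delta_2\ge u)\le(q^{2n}/|G|)^u$. For fixed $\bi,\bi'$ it follows that
\[
\E\,Q^{\Delta_2}\one_{\Delta_2>0}\le2q^{2n}Q/|G|,\qquad \E\,Q^{\Delta_2}\le2.
\]
The number $\Delta_1$ does not depend on the $d_i$. The proportion of pairs $\bi,\bi'$ with exactly $u$ entries in common is at most $C_nK^{-u}$. For these pairs $\Delta_1\le\kappa u$, by \eqref{eq:density}. Hence the average of $Q^{\Delta_1}\one_{\Delta_1>0}$ is at most $C_nQ^\kappa/K$. It remains to use
\[
Q^\Delta\one_{\Delta>0}\le Q^{\Delta_1}\one_{\Delta_1>0}\,Q^{\Delta_2}+Q^{\Delta_2}\one_{\Delta_2>0}.\qedhere
\]
\end{proof}

\subsection*{The entropy bound}
Fix the $d_i$, and put
\[
\theta=\Gamma^{1/2}+Q/|G|,\qquad S=(Jq)^{\delta c}|G|/Q.
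\]
Let $y_0\in\F_q^c$ be uniform and independent of $\Xi$. Call $\Xi x+y_0$ the \emph{label} of $x$. For $y\in\F_q^c$ define
\[
[g]_y=Q\,\E_x|g(x)|\one[\Xi x+y_0=y].
\]
For fixed $g$ and $\Xi$, the average of $[g]_y$ over either $y_0$ or $y$ is $\norm g_1$.

\begin{lemma}\label{lemma:entropy}
For $0\le\tau\le J$ there is a constant $A_\tau$, depending only on $\tau$ and $|\cW|$, such that the following holds for $w\in\cW$ and $0<\eta\le\frac12$. To each $(\Xi,y_0)$ is associated a set of at most $\exp(\eta^{-A_\tau}S)$ bounded functions. For each $F\in\cC_w$ one can choose members $\widetilde F=\widetilde F_{\Xi,y_0}$ of these sets so that
\[
\E_{\Xi,y_0}[F-\widetilde F]_y\le\eta+\eta^{-A_\tau}\theta\qquad\text{for every }y\in X_{w,\tau}.
\]
\end{lemma}

\begin{proof}
Let $\tau=0$. If $\Xi$ is onto, at most $S$ points have labels in $X_{w,0}$. At these points round $F$ to a fixed $\eta$-net of the disc, and put $\widetilde F=0$ elsewhere. If $\Xi$ is not onto, which has probability at most $Q/|G|$, put $\widetilde F=0$.

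Now let $\tau\ge1$ and $F=\cD_wg$. Set $\eta_1=\eta/(2|\cW|)$ and $\eta_2=\eta_1^2/2$. For each $w'\ne w$, Lemma~\ref{lemma:regularity} provides
\[
g'_{w'}=\Psi_{\eta_1}(F_{w',1},\dots,F_{w',t}),\qquad F_{w',l}\in\cC_{w'},
\]
with $\norm{g_{w'}-g'_{w'}}_{w'}\le\eta_1$. Apply the inductive hypothesis to each $F_{w',l}$, with $\eta_2$ in place of $\eta$. Put $\widetilde g_{w'}=\Psi_{\eta_1}(\widetilde F_{w',1},\dots,\widetilde F_{w',t})$. By \eqref{eq:lipschitz},
\begin{equation}\label{eq:children}
\E_{\Xi,y_0}[g'_{w'}-\widetilde g_{w'}]_{y'}\le\eta_1+2\eta_1^{-1}\eta_2^{-A_{\tau-1}}\theta
\qquad(y'\in X_{w',\tau-1}).
\end{equation}

Define $\cD_w^z$ like $\cD_w$, but with the weight $\chi_z(\bi)$ inserted in the average. For each $y\in X_{w,\tau}$ fix a vector $z(y)$ as in Lemma~\ref{lemma:chain}. At points with label $y\in X_{w,\tau}$ put $\widetilde F=\Pi(\cD_w^{z(y)}\widetilde g)$, and put $\widetilde F=0$ at all other points. Given $(\Xi,y_0)$, this function is determined by the $\widetilde F_{w',l}$. So it has at most $\exp(|\cW|t\eta_2^{-A_{\tau-1}}S)$ possible values.

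Fix $y\in X_{w,\tau}$ and $z=z(y)$. Since $F$ is bounded,
\[
[F-\widetilde F]_y\le[\cD_wg-\cD_wg']_y+[\cD_wg'-\cD^z_wg']_y+[\cD^z_wg'-\cD^z_w\widetilde g]_y.
\]
The functions in the first two brackets do not depend on $y_0$, and $g'$ does not depend on $\Xi$. Averaging first over $y_0$, we find that these terms have expectations at most $|\cW|\eta_1$ and $\Gamma^{1/2}$, by \eqref{eq:duality} and Lemma~\ref{lemma:sample} respectively.

If $x$ has label $y$ and $\chi_z(\bi)\ne0$, then $x+(w'-w)\cdot d_\bi$ has label
\[
y_{w'}=y+(\beta_{w'}-\beta_w)z\in X_{w',\tau-1},
\]
because $w'-w\in V$. The third term is therefore at most
\[
(\E'_\bi\chi_z)\sum_{w'\ne w}[g'_{w'}-\widetilde g_{w'}]_{y_{w'}}
\le\sum_{w'\ne w}\Big([g'_{w'}-\widetilde g_{w'}]_{y_{w'}}+2|\E'_\bi\chi_z-1|\,[1]_{y_{w'}}\Big).
\]
The first summand is controlled by \eqref{eq:children}, and the second has expectation at most $2\Gamma^{1/2}$. The contributions which do not involve $\theta$ or $\Gamma$ add up to at most $2|\cW|\eta_1=\eta$. The induction is completed by taking $A_\tau$ large.
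\end{proof}

\subsection*{Conclusion}
We can now prove Proposition~\ref{prop:main}. Since $1+\kappa\to1/\gamma_M$ as $\nu\to\infty$, we may fix $\nu$ with $\gamma(1+\kappa)<1$. Choose integers $c,m$, and then $\delta>0$, so that
\[
\gamma<(1-\delta)\frac cm,\qquad \kappa\,\frac cm<1-\gamma,\qquad c+2n<m.
\]
We may assume that $q$ is large. Lemma~\ref{lemma:sample} then applies, and there is $\eps_0>0$ such that
\begin{equation}\label{eq:parameters}
\E\,\theta\le Cq^{-\eps_0},\qquad q\le S\le Cq^{-\eps_0}K.
\end{equation}

Fix $j$, the corresponding set $\cW$, and any $w\in\cW$. Apply Lemma~\ref{lemma:entropy} with $\tau=J$ and with $\eta^2$ in place of $\eta$, and average over $y\in\F_q^c$. Take the union of the resulting sets over the $q^{c(m+1)}$ choices of $(\Xi,y_0)$. We obtain a set of at most $\exp(C\eta^{-2A}S)$ functions, which approximates each element of $\cC_w$ in $L^1$ to within $\eta^2+\eta^{-2A}\theta$. Here $A$ is a constant which we take independent of $j$.

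Let $\mathcal N_j$ consist of the images under $\Psi_\eta$ of all $\lceil\eta^{-2}\rceil$-tuples from this set. Then $\log|\mathcal N_j|\le C\eta^{-2A-2}S$. By Lemma~\ref{lemma:regularity} and \eqref{eq:lipschitz}, for every bounded $f_j$ there is $\widetilde f_j\in\mathcal N_j$ with
\[
\norm{f_j-\widetilde f_j}_w\le3\eta+2\eta^{-2A-1}\theta.
\]
Lemma~\ref{lemma:CS} gives $|\Lambda(f)|^E\le\norm{f_j}_w+n^2/K$, with an exponent $E$ which may be taken independent of $j$. Apply this with $(f_j-\widetilde f_j)/2$ in the $j$-th place, to replace the functions one at a time. The result is
\[
\sup_f|\Lambda(f)|\le\max_{f\in\mathcal N_1\times\dots\times\mathcal N_k}|\Lambda(f)|
+C\big(\eta+\eta^{-2A-1}\theta+K^{-1}\big)^{1/E}.
\]
The sets $\mathcal N_j$ depend on the $d_i$ but not on the signs. So \eqref{eq:finite}, Jensen's inequality and \eqref{eq:parameters} yield
\[
W(K)\le C\big(\eta^{-2A-2}q^{-\eps_0}\big)^{1/2}+C\big(\eta+\eta^{-2A-1}q^{-\eps_0}\big)^{1/E}.
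\]
Take $\eta=q^{-\eps_0/(2A+3)}$. This proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:main}. \qed

\section{Extensions}

\begin{proof}[Proof of Theorem~\ref{thm:maximal}]
Linearize the supremum by letting $\xi$ depend on $x$. In the coordinates of \S\ref{section:prelim}, this multiplies $f_1$ by a unimodular function and inserts a factor $e^{i\xi(x)d}$ in $\cT$. Define $U^\sharp$ like $U$, with this factor inserted and with an additional supremum over real functions $\xi$. The proof of Lemma~\ref{lemma:ltwo} applies unchanged to $T^*_\omega$ and $U^\sharp$. By symmetrization, it suffices to bound $\E\,U^\sharp(\rho)^2$, where $\rho=(Np)^{-1}\sigma s\one_{[-N,N]}$.

Apply Cauchy--Schwarz in $x$, and call the two summation variables $d$ and $d+h$. For fixed $h$ the exponential depends only on $x$, and takes the place of $f_1$. Thus
\[
U^\sharp(\rho)^2\le\sum_{|h|\le2N}U\big(\rho(\cdot)\rho(\cdot+h)\big).
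\]
The term $h=0$ has expectation $O((Np)^{-1})$. For $h\ne0$, split the values of $d$ according to the parity of $\lfloor d/h\rfloor$. In each class the pairs $\{d,d+h\}$ are disjoint. The products $\sigma_d\sigma_{d+h}$ and $s(d)s(d+h)$ are therefore independent signs and independent selectors of mean $p^2\ge N^{-2\gamma}$. Since $2\gamma<\gamma_M$, Lemma~\ref{lemma:transfer} and Proposition~\ref{prop:main} bound the expectation of this term by $C(Np)^{-2}Np^2N^{-\eps}=CN^{-1-\eps}$. Sum over $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
Take $k=\ell+1$ and $b_j=j-1$. We may assume that the $f_j$ are bounded. Write $a_n=\prod_{j\le\ell}f_j\circ\tau^{jn}$. Let $U^\flat(\rho)$ be the supremum of $\norm{\sum_n\rho(n)a_n}_{L^1}$ over all systems and all bounded $f_j$. Composing with $\tau^x$ and averaging over $0\le x<N$ shows that $U^\flat\le U$.

Let $s_n$ be the selectors, and put $\rho_N(n)=(s_n-n^{-\gamma})\one_{1\le n\le N}$. On each block $2^u\le n<2^{u+1}$, apply symmetrization, Lemma~\ref{lemma:transfer} with $p=2^{-u\gamma}$, and Proposition~\ref{prop:main}. Summing over the blocks gives $\E\,U^\flat(\rho_N)\le CN^{1-\gamma-\eps}$ for some $\eps>0$. Hence, if $N_i=i^A$ with $A$ a large integer, then almost surely
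\[
\sum_iN_i^{\gamma-1}U^\flat(\rho_{N_i})<\infty.
\]

Fix such an outcome. Taking $f_j=1$ shows that $\sum_{n\le N}s_n\sim\sum_{n\le N}n^{-\gamma}$ along the $N_i$. By monotonicity the same holds along all $N$. In every system, $N^{\gamma-1}\sum_n\rho_N(n)a_n\to0$ almost everywhere along the $N_i$. This too extends to all $N$, because
\[
\sum_{N_i<n\le N_{i+1}}(s_n+n^{-\gamma})=o(N_i^{1-\gamma}).
\]
The random averages thus differ by $o(1)$, almost everywhere and in $L^2$, from the averages of $a_n$ with weights $n^{-\gamma}$. By summation by parts, the weighted averages converge in either sense whenever the unweighted ones do, and have the same limit.
\end{proof}

\section{Long Progressions}

It remains to prove Proposition~\ref{prop:long}. The number of steps in Lemma~\ref{lemma:chain} grows with $B$, so errors can no longer be allowed to increase from step to step. We will correct them at each step, at a small cost in entropy. The reconstruction proceeds along a convex front, in the spirit of the coding arguments of \cite{bl}.

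The correction rests on a variant of the local-to-global correlation lemma of Barak, Raghavendra and Steurer \cite{brs}. Its proof is given at the end of the section.

\begin{lemma}\label{lemma:rank}
Let $X,X'$ be finite sets. Let $A,P:L^2(X')\to L^2(X)$ have matrices satisfying $|A(x,x')|\le P(x,x')$. Suppose that $0<\theta\le1$ and $\norm{Pg-\E g}_2\le\frac14\theta^2\norm g_2$ for all $g$. Then at most $16\theta^{-4}$ singular values of $A$ are $\ge\theta$. Moreover, the image under $A$ of the ball of radius $\theta$ can be partitioned into $\exp(C\theta^{-5})$ sets of diameter at most $4\theta^2$.
\end{lemma}

Choose $c$ with $2c(1-\gamma)\ge c+2$, and let $m=2c$. Then $K\ge q^{c+2}$. Note that $k\le3B$. Since $W(K)\le1$, we may assume that $B\le q^{1/100}$. Put
\[
\lambda=q^{-1/10},\qquad\theta=\lambda/(12k^2).
\]
For $0\le l\le c$ and $y\in\F_q^l$, the \emph{cell} $H(y)$ is the set of points of $G$ whose first $l$ coordinates are $y$. Let $Y$ be the image in $\F_q$ of $\Z\cap[-4B^2,B^2]$. For $1\le l\le c$, let $I_{l,j}$ be the set of $i$ such that the first $l$ coordinates of $d_i$ are $(0,\dots,0,2b_j)$. Define
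\[
\cD_{l,j}f(x)=\frac{q^l}K\sum_{i\in I_{l,j}}\sigma_i\prod_{h\ne j}f_h\big(x+(b_h-b_j)d_i\big).
\]
A bounded tuple $f$ is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\big\|f_j-\Pi\big(\lambda^{-1}\overline{\cD_{l,j}f}\big)\big\|_{L^2(H(y))}\le\theta/4
\end{equation}
for all $1\le l\le c$, all $j$, and all $y\in Y^{l-1}\times\F_q$. The zero tuple is admissible.

\begin{lemma}\label{lemma:admissible}
$W(K)\le\E\sup_{f\text{ admissible}}|\Lambda(f)|+CB^C\lambda$.
\end{lemma}

\begin{proof}
Let $f$ maximize $\operatorname{Re}\Lambda(f)-\frac\lambda2\sum_j\norm{f_j}_2^2$ among bounded tuples. Then $|\Lambda(f)|\ge\sup|\Lambda|-k\lambda$. Varying a single value of $f_j$ shows that
\[
f_j(x)=\Pi\big(\lambda^{-1}\overline{\E_i\Phi_{j,x}(i)}\big),\qquad
\Phi_{j,x}(i)=\sigma_i\prod_{h\ne j}f_h(x+(b_h-b_j)d_i).
\]
Choose $R\in GL_m(\F_q)$ and $u,v\in G$ uniformly and independently. Put $d_i'=Rd_i+u$ and $f'_j(Rx+b_ju+v)=f_j(x)$. The new sample $(d',\sigma)$ has the same law as $(d,\sigma)$. Using primes for objects formed from it, we have $\Lambda'(f')=\Lambda(f)$ and
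\[
\cD'_{l,j}f'(Rx+b_ju+v)=\E_i\chi_i\Phi_{j,x}(i),\qquad\chi_i=q^l\one[i\in I'_{l,j}].
\]

With respect to $(R,u)$, each $\chi_i$ has mean $1$. The covariance of $\chi_i$ and $\chi_{i'}$ has modulus at most $q^l$ if $d_i=d_{i'}$, and at most $q^l/|G|$ otherwise. The expected proportion of pairs with $d_i=d_{i'}$ is at most $2/K$. The mean square of $\E_i(\chi_i-1)\Phi_{j,x}(i)$ is therefore at most $3q^c/K\le3q^{-2}$.

Because of $v$, the preimage $x$ of any fixed point is uniform and independent of $(R,u)$ and of the original sample. By Chebyshev's inequality, each condition \eqref{eq:admissible} fails for $f'$ with probability at most $48(q\lambda\theta)^{-2}$. There are at most $CB^Cq$ conditions. So $f'$ is admissible for the new sample except with probability $CB^Cq^{-1}\lambda^{-4}\le CB^C\lambda$.
\end{proof}

For $y=(y',u)\in\F_q^{l-1}\times\F_q$ and $h\ne j$, let
\[
y_{j,h}=\big(y',\,u+2b_j(b_h-b_j)\big).
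\]
On $H(y)$, the function $\cD_{l,j}f$ involves $f_h$ only on $H(y_{j,h})$. Consider the positive operator
\[
P_hg(x)=\frac{q^l}K\sum_{i\in I_{l,j}}g(x+(b_h-b_j)d_i)
\]
from $L^2(H(y_{j,h}))$ to $L^2(H(y))$. Up to translation it is a convolution, and its expectation is the averaging operator. Each of its Fourier coefficients is a mean of $K$ independent variables of modulus and variance at most $q^c$. Since $Kq^{-c}\theta^4\ge q/C$, Bernstein's inequality and a union bound apply. They show that all the $P_h$ satisfy the hypothesis of Lemma~\ref{lemma:rank}, except with probability $C/q$. Assume from now on that they do.

\begin{lemma}\label{lemma:step}
Fix $j$, $l$ and $y\in Y^{l-1}\times\F_q$. Let $\mathcal F$ be a set of admissible tuples. Suppose that, for each $h\ne j$, their $h$-th components have diameter at most $\theta$ in $L^2(H(y_{j,h}))$. Then $\mathcal F$ can be partitioned into $\exp(Ck\theta^{-5})$ classes, in each of which the $j$-th components have diameter at most $\theta$ in $L^2(H(y))$.
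\end{lemma}

\begin{proof}
Fix $\widetilde f\in\mathcal F$. For $f\in\mathcal F$ write $e_h=f_h-\widetilde f_h$. Telescoping twice shows that
\[
\Big|\prod_hf_h-\prod_h\widetilde f_h-\sum_he_h\prod_{h'\ne h}\widetilde f_{h'}\Big|
\le\sum_{h<h'}|e_h||e_{h'}|\le\frac k2\sum_h|e_h|^2,
\]
where all indices differ from $j$ and each function is evaluated at its own point. Consequently, on $H(y)$,
\[
\cD_{l,j}f=\cD_{l,j}\widetilde f+\sum_{h\ne j}A_he_h+\mathcal R,\qquad|\mathcal R|\le\frac k2\sum_{h\ne j}P_h(|e_h|^2).
\]
Here the linear operators $A_h$ are independent of $f$, and $|A_h|\le P_h$ entrywise. Since $|e_h|\le2$, we have $\norm{P_h(|e_h|^2)}_2\le\theta^2+\theta^3/2\le2\theta^2$. Thus $\norm{\mathcal R}_2\le k^2\theta^2$.

Partition $\mathcal F$ according to the positions of the $A_he_h$, using Lemma~\ref{lemma:rank}. Two members $f,f'$ of one class satisfy
\[
\norm{\cD_{l,j}f-\cD_{l,j}f'}_{L^2(H(y))}\le4k\theta^2+2k^2\theta^2\le\lambda\theta/2.
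\]
By \eqref{eq:admissible}, $\norm{f_j-f_j'}_{L^2(H(y))}\le\theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:long}]
Let $E_l$ be the least number with this property: for each $y\in Y^l$, the admissible tuples can be partitioned into at most $e^{E_l}$ classes, in each of which every component has diameter at most $\theta$ in $L^2(H(y))$. A cell of level $c$ has $q^c$ points, so $E_c\le Ckq^c\log(1/\theta)$.

Let $y'\in Y^{l-1}$. Begin with the common refinement of the partitions for the cells $H(y',u)$, $u\in Y$. Assign to a pair $(j,u)$, where $u\in\Z$, the \emph{time} $u-b_j^2$. We treat the pairs with times $0,1,\dots,q-1$ in order of time, applying Lemma~\ref{lemma:step} with $y=(y',u)$ in each current class. The pairs required by its hypothesis have times
\[
u+2b_j(b_h-b_j)-b_h^2=(u-b_j^2)-(b_h-b_j)^2.
\]
These are earlier by at least $1$ and at most $4B^2$. Such a pair has either been treated already, or has a time in $[-4B^2,-1]$. In the second case its position lies in $Y$, and it is covered by the initial partition.

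At the end, every $j$ and every residue $u$ modulo $q$ have been treated. Hence
\[
E_{l-1}\le6B^2E_l+Ck^2q\theta^{-5}.
\]
Iterating $c$ times gives $E_0\le CB^Cq^{c+1}\le CB^CK/q$.

Choose one representative of each class of the final partition. Passing to the representative changes $\Lambda(f)$ by at most $k\theta$. Let $I=\bigcup_jI_{1,j}$. As $b_1=0$, this set contains every $I_{l,j}$. The representatives can therefore be chosen to depend only on the $d_i$ and on the signs $\sigma_i$ with $i\in I$. The terms with $i\in I$ contribute at most $|I|/K$ to $\Lambda$, and $\E|I|/K\le k/q$. Applying \eqref{eq:finite} to the other terms,
\[
\E\sup_{f\text{ admissible}}|\Lambda(f)|\le k\theta+Ck/q+CB^Cq^{-1/2}.
\]
Together with Lemma~\ref{lemma:admissible}, this proves the proposition and Theorem~\ref{thm:long}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:rank}]
Suppose that $t\ge1$ singular values are $\ge\theta$. Arrange the corresponding orthonormal singular vectors as functions $u:X\to\mathbb C^t$ and $v:X'\to\mathbb C^t$. Then $\norm u_2^2=\norm v_2^2=t$, and
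\[
\theta t\le\E_x\sum_{x'}P(x,x')\,|\langle v(x'),u(x)\rangle|.
\]
Put $u^\circ=u\otimes\overline u/|u|$, with value $0$ where $u=0$, and define $v^\circ$ likewise. Then $|u^\circ|=|u|$. By orthonormality,
\[
|\E u^\circ|^2\le\E_{x_1,x_2}|\langle u(x_1),u(x_2)\rangle|\le t^{1/2},
\]
and the same holds for $v^\circ$. Since $\norm P\le2$, Cauchy--Schwarz gives
\[
\theta^2t^2\le\big\langle P|v|,|u|\big\rangle\,\langle Pv^\circ,u^\circ\rangle\le2t\big(t^{1/2}+\tfrac14\theta^2t\big).
\]
Hence $t\le16\theta^{-4}$.

It follows that $A$ is the sum of an operator of norm at most $\theta$ and an operator of norm at most $2$ and rank at most $16\theta^{-4}$. Under the second, the image of the ball of radius $\theta$ is covered by $(5/\theta)^{32\theta^{-4}}$ balls of radius $\theta^2$. This gives the required partition.
\end{proof}

\end{document}
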